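\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\FF}{\mathbb{F}_3}
\newcommand{\logs}{\log^{*}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On Ul'yanov's problems for rearranged trigonometric and Walsh series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ul'yanov asked in 1964 for the optimal Weyl multipliers of the rearranged trigonometric and Walsh systems, and for the optimal multipliers of unconditional convergence. The known necessary and sufficient conditions differ by a factor of $\log n$. We solve both problems up to a factor of $\logs n$, and in particular completely on the scale of iterated logarithms: the classical conditions for general orthogonal series cannot be improved there. The proof combines time-frequency telescoping on a Cantor group with a device that levels the heights of a maximal partial sum.
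\end{abstract}

\maketitle

\section{Introduction}

Let $(\varphi_n)_{n\geq 0}$ be either the trigonometric system $\varphi_n(x)=e^{2\pi i nx}$ or the Walsh-Paley system on $[0,1)$. By the theorems of Carleson \cite{Car} and Billard \cite{Bil}, the series $\sum_n c_n\varphi_n$ converges a.e.\@ whenever $\sum_n|c_n|^2<\infty$. The order of the terms is essential. Kolmogorov stated in \cite{KM}, and Zahorski showed in \cite{Zah}, that a rearranged Fourier series of an $\mathrm{L}^2$ function can diverge a.e. One is thus led to the stronger assumption
\begin{equation}\label{eqweyl}
\sum_{n=1}^{\infty}|c_n|^2\,w(n)<\infty ,
\end{equation}
where $w$ is positive and nondecreasing. The sequence $w$ is called
\begin{itemize}
\item an \emph{RC-multiplier} if (\ref{eqweyl}) implies a.e.\@ convergence of $\sum_n c_n\varphi_{\sigma(n)}$ for every permutation $\sigma$ of the positive integers,
\item a \emph{UC-multiplier} if (\ref{eqweyl}) implies a.e.\@ convergence of $\sum_n c_{\sigma(n)}\varphi_{\sigma(n)}$ for every such $\sigma$.
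\end{itemize}
The theorem of Rademacher \cite{Rad} and Menshov \cite{Men} says that $\log^2 n$ is an RC-multiplier, and a theorem of Tandori \cite{Tan} shows that $w$ is a UC-multiplier when
\begin{equation}\label{eqtandori}
\sum_{n}\frac{\log n}{n\,w(n)}<\infty .
\end{equation}
Both results hold for all orthonormal systems and are sharp in that generality.

Ul'yanov \cite{Uly} posed the problems of finding the optimal multipliers of both kinds for the trigonometric and Walsh systems; see \cite{Kar} for their history. The strongest necessary conditions known to us are due to Bochkarev \cite{Boc} and Nakata \cite{Nak} in the Walsh case, and to Karagulyan \cite{Kar} in the trigonometric case. They state that no sequence $w(n)=o(\log n)$ is an RC-multiplier, and that every UC-multiplier satisfies $\sum_n 1/(n\,w(n))<\infty$. In each problem this leaves a gap of $\log n$.

We reduce the gap to $\logs n$. This is the smallest $k\geq 1$ such that the $k$-fold iterate of $\log_2$ takes $n$ to a number not exceeding $1$.

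\begin{theorem}\label{thmmain}
The following holds for the trigonometric system and for the Walsh system.
\begin{itemize}
\item[(a)] If \,$\displaystyle\liminf_{n\to\infty}\frac{w(n)\logs n}{\log^2 n}=0$,\, then $w$ is not an RC-multiplier.
\item[(b)] If \,$\displaystyle\sum_{n}\frac{\log n}{n\,w(n)\logs n}=\infty$,\, then $w$ is not a UC-multiplier.
\end{itemize}
In both cases the rearranged series can be chosen so that the real parts of its partial sums are unbounded at almost every point.
\end{theorem}

Since $\logs n$ grows more slowly than any fixed iterate of the logarithm, this decides both problems for all finite products of powers of iterated logarithms. For instance, let $w(n)=(\log n)^{\alpha}(\log\log n)^{\beta}$ for large $n$. It is an RC-multiplier precisely when $\alpha>2$, or $\alpha=2$ and $\beta\geq 0$. It is a UC-multiplier precisely when $\alpha>2$, or $\alpha=2$ and $\beta>1$. Applying the theorem to $w(2n+1)$ and taking real parts, one gets the same statements for the system of sines and cosines.

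Theorem \ref{thmmain} will follow from a finite statement. Put
$$ K(N):=\frac{\log N}{\sqrt{\logs N}} . $$

\begin{theorem}\label{thmfinite}
There is an absolute constant $c>0$ with the following property. For every sufficiently large power of two $N$ there are distinct integers $n_1,n_2,\ldots\in[N/2,N)$ and complex numbers $c_1,c_2,\ldots$ such that $\sum_j|c_j|^2\leq 1$ and
$$ \Big|\Big\{x\in[0,1)\,:\,\max_{k}\Big|\sum_{j\leq k}c_j\varphi_{n_j}(x)\Big|\geq c\,K(N)\Big\}\Big|\geq\frac14 . $$
\end{theorem}

The Rademacher-Menshov inequality shows that $K(N)$ cannot be replaced by anything of larger order than $\log N$. Karagulyan \cite{Kar} proved that the maximal partial sum operator of $N$ rearranged exponentials can have norm comparable to $\log N$ on $\mathrm{L}^2$, and norm at least a multiple of $\sqrt{\log N}$ from $\mathrm{L}^2$ to $\mathrm{L}^{2,\infty}$. It is the latter norm that governs a.e.\@ convergence, and Theorem \ref{thmfinite} raises its lower bound to $K(N)$. We have not been able to remove the factor $\logs N$, so the existence of an RC-multiplier of order $o(\log^2 n)$ is left undecided.

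Our first step resembles the scheme used by Kova\v{c} in \cite{Kov}. There one works on the square of a Cantor group, introduces a Bellman function that depends on frequency as well as on position and scale, computes its first-order differences exactly, and telescopes. We telescope partial sums for a lower bound. The frequencies are ordered by their slopes, as in the construction from \cite{Kar}, which relies on directional Hilbert transforms (see also \cite{Dem}). Then the differences have the same sign at all scales. The resulting maximal function is large in $\mathrm{L}^2$, but its mass is divided among about $\log N$ different heights, so it is not large in $\mathrm{L}^{2,\infty}$.

The new step, carried out in Section \ref{seclevel}, brings these heights to a common level. We multiply the polynomial by an exponential sum in additional variables, whose height is determined by the nullity of a matrix with affine entries. The problem then turns into one of linear algebra over $\FF$. Encoding computations by ranks of such matrices is a known technique in complexity theory \cite{IK}, from which we borrow Property (N4) below.

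\section{Time-frequency decomposition of the partial sums}

Compact groups are equipped with the Haar probability measure, denoted $|\cdot|$. Constants implicit in $\lesssim$, $\gtrsim$, and $O(\cdot)$ are absolute. An \emph{ordered polynomial} is a finite combination $F=\sum_{j}c_j\chi_j$ of distinct characters, together with an order of its terms. We write
$$ F^{*}:=\max_{k\geq 0}\Big|\sum_{j\leq k}c_j\chi_j\Big|,\qquad F^{+}:=\max_{k\geq 0}\,\re\sum_{j\leq k}c_j\chi_j . $$
When $F_1,F_2,\ldots$ have disjoint spectra, we order their sum by listing the terms of $F_1$ first, then those of $F_2$, etc. In particular, each $F_1+\cdots+F_k$ is a partial sum.

Let $m$ be a large integer, $\omega:=e^{2\pi i/3}$, and $R:=\FF[T]/(T^m)$. For a nonzero element $u=\sum_{l=0}^{m-1}u_lT^l$ let $v(u)$ be the smallest $l$ with $u_l\neq 0$. Set $\sgn u:=1$ if this coefficient is $1$ and $\sgn u:=-1$ if it is $2$. We also put $v(0):=\infty$. If $v(u)+v(u')<m$, then $v(uu')=v(u)+v(u')$ and $\sgn(uu')=\sgn u\,\sgn u'$, while otherwise $uu'=0$. With $e(u):=\omega^{u_{m-1}}$, the characters of $R^2\cong\FF^{2m}$ are
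$$ (x_1,x_2)\mapsto e(\xi_1x_1+\xi_2x_2),\qquad(\xi_1,\xi_2)\in R^2 . $$

For $0\leq k<m$ define the Haar-type function $\mathbf{h}_k$ on $R$ to be $\sgn u$ when $v(u)=k$ and $0$ otherwise. To a word $J=j_0j_1\ldots j_k$ in the alphabet $\{0,1,2\}$ we associate the slope $j=\sum_{l\leq k}j_lT^l$ and the wave packet
$$ f_J(x_1,x_2):=\mathbf{h}_k(x_2-jx_1) . $$
The function $\mathbf{h}_k$ depends only on $u_0,\ldots,u_k$ and has mean zero in $u_k$. Hence the spectrum of $f_J$ lies in
$$ \big\{(-jb,b)\,:\,b\in R,\ v(b)=m-1-k\big\} . $$
An element of this set determines $k$ and $j\bmod T^{k+1}$, so different words give disjoint spectra. Let
$$ f:=\sum_{J}f_J , $$
where $J$ runs over the nonempty words of length at most $m$ in the dictionary order $\prec$. There are $3^{k+1}$ words of length $k+1$ and each has $\|f_J\|_2^2=2\cdot 3^{-k-1}$. Thus
\begin{equation}\label{eqnorm}
\|f\|_2^2=2m .
\end{equation}

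For a word $I$ we introduce the Bellman function and its first-order difference,
$$ \mathcal{B}(I,x):=\sum_{J\prec I}f_J(x),\qquad \Box\mathcal{B}(I,x):=\mathcal{B}(I,x)-\mathcal{B}(I',x) . $$
Here $I'$ is $I$ without its last letter, and $\mathcal{B}$ vanishes for the empty word.

\begin{lemma}\label{lmdifference}
Let $x=(x_1,tx_1)$, where $t\in R$ and $v(x_1)=\rho<m$. For $0\leq s<m-\rho$ we have
$$ \Box\mathcal{B}(t_0\ldots t_s,x)=\begin{cases}3^{\rho}\sgn x_1 & \text{if } t_s=1,\\ 0 & \text{otherwise.}\end{cases} $$
\end{lemma}

\begin{proof}
Note that $f_J(x)=\mathbf{h}_k\big((t-j)x_1\big)$. The difference is the sum of $f_J(x)$ over the word $t_0\ldots t_{s-1}$ (if $s>0$) and over all words beginning with $t_0\ldots t_{s-1}d$ for some $d<t_s$. The first word contributes nothing, because $v(t-j)>k$ for it. For the others $(t-j)x_1$ has valuation $s+\rho$ and sign $\sgn(t_s-d)\sgn x_1$. Only words of length $s+\rho+1$ contribute, and there are $3^\rho$ of them for each $d$. Finally, $\sum_{d<t_s}\sgn(t_s-d)$ equals $0,1,0$ for $t_s=0,1,2$ respectively.
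\end{proof}

Each $\mathcal{B}(I,\cdot)$ is a partial sum of $f$, so telescoping in $s$ gives
\begin{equation}\label{eqtelescoped}
f^{*}(x_1,tx_1)\geq 3^{\rho}\,\#\{0\leq s<m-\rho\,:\,t_s=1\},\qquad\rho=v(x_1) .
\end{equation}
For fixed $x_1$ the set $x_1R$ has measure $3^{-\rho}$, and its elements $tx_1$ correspond bijectively to the words $t_0\ldots t_{m-\rho-1}$. For large $m$, Chebyshev's inequality and (\ref{eqtelescoped}) yield
\begin{equation}\label{eqshell}
\big|\big\{x_2\,:\,f^{*}(x_1,x_2)\geq 3^{\rho}m/12\big\}\big|\geq{\textstyle\frac12}\,3^{-\rho}
\quad\text{whenever } v(x_1)=\rho\leq m/2 .
\end{equation}

\section{Leveling the maximal function}\label{seclevel}

We now compensate for the factor $3^\rho$ in (\ref{eqshell}). Consider a finite system of homogeneous linear equations over $\FF$ in $p$ unknowns, whose coefficients are affine functions of a parameter $x\in\FF^d$. Let $\kappa(x)$ be the dimension of its solution space. We then say that the function $\kappa$ has a \emph{presentation with $p$ unknowns}. The number of equations is not restricted.

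\begin{lemma}\label{lmlevel}
Let $F$ be an ordered polynomial on $\FF^d$ and let $\kappa$ have a presentation with $p$ unknowns. There is an ordered polynomial $\widetilde{F}$ on $\FF^d\times\FF^{2p+d}$ such that $\|\widetilde{F}\|_2=\|F\|_2$ and, for every $x\in\FF^d$,
$$ \widetilde{F}^{*}(x,\cdot)\geq 3^{d/2+\kappa(x)}F^{*}(x)\quad\text{on a set of measure at least }3^{-d-2\kappa(x)} . $$
\end{lemma}

\begin{proof}
Write the system as $M_0(x)\xi=0$ and put $q:=p+d$. There are fewer than $3^q$ nonzero vectors of the form $M_0(x)\xi$. A uniformly random matrix with $q$ rows annihilates any given one of them with probability $3^{-q}$, so some such matrix $A$ annihilates none. Then $M(x):=AM_0(x)$ is a $q\times p$ matrix with affine entries and with $\dim\ker M(x)=\kappa(x)$ for all $x$. For $y\in\FF^p$ and $z\in\FF^q$ define
$$ \Phi(x,y,z):=3^{-(p+q)/2}\sum_{\xi\in\FF^p,\ \eta\in\FF^q}\omega^{\eta\cdot M(x)\xi+\xi\cdot y+\eta\cdot z},\qquad \widetilde{F}:=F\,\Phi . $$

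For fixed $\xi,\eta$ the function $x\mapsto\omega^{\eta\cdot M(x)\xi}$ is a unimodular multiple of a character. If $F=\sum_jc_j\chi_j$, then the term of $\chi_j\Phi$ indexed by $(\xi,\eta)$ is therefore a multiple of a character in $(x,y,z)$. This character determines first $(\xi,\eta)$ and then $j$. Consequently, the functions $\chi_j\Phi$ have norm $1$ and disjoint spectra. Ordering them by $j$ we get $\|\widetilde{F}\|_2=\|F\|_2$ and $\widetilde{F}^{*}\geq F^{*}|\Phi|$.

Summation in $\eta$ gives
$$ \Phi(x,y,z)=3^{d/2}\sum_{\xi\,:\,M(x)\xi=-z}\omega^{\xi\cdot y} . $$
Its modulus is $3^{d/2+\kappa(x)}$ when $z$ is in the range of $M(x)$ and $y$ annihilates the kernel. These two conditions define a set of measure $3^{p-\kappa(x)-q}\cdot 3^{-\kappa(x)}=3^{-d-2\kappa(x)}$.
\end{proof}

We want $\kappa+v(x_1)$ to be nearly constant, using as few unknowns as possible. Index the coordinates of $h\in\FF^\ell$ by $0,\ldots,\ell-1$. The \emph{type} of $h$ is the triple $\nu=(\nu_0,\nu_1,\nu_2)$, where $\nu_d$ counts the coordinates equal to $d$. Presentations have the following properties.
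\begin{itemize}
\item[(N1)] If $\kappa_1,\kappa_2$ have presentations with $p_1,p_2$ unknowns, then $\kappa_1+\kappa_2$ has one with $p_1+p_2$ unknowns.
\item[(N2)] Multiplying $\kappa$ by the indicator of $\{x: x_k=0\text{ for all }k\in S\}$ requires no new unknowns.
\item[(N3)] For a linear form $\lambda$ the indicator of $\{\lambda\neq 0\}$ has a presentation with $2$ unknowns.
\item[(N4)] The indicator of the set of $h\in\FF^\ell$ of a given type $\nu$ has a presentation with at most $3(\ell+1)^3$ unknowns.
\end{itemize}
For (N1) use disjoint sets of unknowns. For (N2) add the equations $x_k\xi_i=0$ for all $k\in S$ and all $i$. For (N3) take $(\lambda(x)-1)\xi_1=(\lambda(x)-2)\xi_2=0$.

To verify (N4), form a directed graph on the integer triples $\mu$ with $0\leq\mu_d\leq\nu_d$, whose edges increase one coordinate by $1$. Each edge $\mathsf{e}$ carries an unknown $\xi_{\mathsf{e}}$. If $\mathsf{e}$ leaves $\mu$ and increases $\mu_d$, we impose
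$$ (h_{|\mu|}-d)\,\xi_{\mathsf{e}}=0,\qquad|\mu|:=\mu_0+\mu_1+\mu_2, $$
and call $\mathsf{e}$ open when $h_{|\mu|}=d$. At each vertex other than $0$ and $\nu$ we require the incoming and the outgoing unknowns to have equal sums. At most one open edge leaves any vertex, so there is a unique maximal open path from $0$. Induction on $|\mu|$ shows that a solution vanishes off this path and is constant along it. A nonzero solution exists exactly when the path ends at $\nu$, that is, when $h$ has type $\nu$.

The next lemma provides a large jump of the nullity, governed by a very reliable test.

\begin{lemma}\label{lmjump}
Let $u$ be a sufficiently large integer and $\ell:=\lfloor u^{1/25}\rfloor$. There is a function $\theta_u$ on $\FF^\ell$ that has a presentation with $O(u)$ unknowns and satisfies
$$ \theta_u(0)=0,\qquad\big|\{h\,:\,\theta_u(h)\neq u\}\big|\leq 2^{-u^{1/50}} . $$
\end{lemma}

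\begin{proof}
Let $\Delta(h)$ count the tuples $(i_1,\ldots,i_{20})\in\{0,\ldots,\ell-1\}^{20}$ with $h_{i_1}+\cdots+h_{i_{20}}\neq 0$. By (N1) and (N3) it has a presentation with $2\ell^{20}$ unknowns. Since $\frac23(1-\re\omega^s)$ is the indicator of $s\neq 0$ in $\FF$,
$$ \Delta(h)={\textstyle\frac23}\Big(\ell^{20}-\re\,(\nu_0+\nu_1\omega+\nu_2\omega^2)^{20}\Big) , $$
where $\nu$ is the type of $h$. We also write this number as $\Delta(\nu)$. Call $\nu$ \emph{balanced} if $|\nu_d-\ell/3|\leq\ell^{3/4}$ for $d=0,1,2$. For balanced types
$$ \Delta(\nu)={\textstyle\frac23}\ell^{20}+O(\ell^{15}) . $$
Let $\Delta_1$ be the largest of these values and $b:=\lfloor u/\Delta_1\rfloor$. Using $\ell^{25}\leq u$, we get for balanced $\nu$
$$ 0\leq u-b\Delta(\nu)\leq\Delta_1+b\big(\Delta_1-\Delta(\nu)\big)\lesssim\ell^{20}+u\ell^{-5}\lesssim u\ell^{-5} . $$
Now define
$$ \theta_u(h):=b\Delta(h)+\sum_{\nu\text{ balanced}}\big(u-b\Delta(\nu)\big)\,\mathbf{1}_{\{h\text{ has type }\nu\}} . $$
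There are at most $(\ell+1)^2$ types. By (N1) and (N4) the required number of unknowns is at most $2b\ell^{20}+O(\ell^2\cdot u\ell^{-5}\cdot\ell^3)=O(u)$. The type of $h=0$ is not balanced and $\Delta(0)=0$, so $\theta_u(0)=0$. If the type of $h$ is balanced, then $\theta_u(h)=u$. By Hoeffding's inequality the remaining $h$ have measure at most $6e^{-2\sqrt{\ell}}\leq 2^{-u^{1/50}}$.
\end{proof}

For $a\in\FF^n$ we again let $v(a)$ be the index of the first nonzero coordinate.

\begin{lemma}\label{lmvaluation}
There is an absolute constant $U$ with the following property. For every power of two $n>U$ there are a function $\kappa$ on $\FF^n$, having a presentation with $O(n\logs n)$ unknowns, and a set $\mathcal{R}\subseteq\{0,\ldots,n-1\}$ with $\#\mathcal{R}\geq n/2$, such that for each $\rho\in\mathcal{R}$ at least half of the vectors $a$ with $v(a)=\rho$ satisfy
\begin{equation}\label{eqlevel}
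n-U\leq\kappa(a)+\rho\leq n .
\end{equation}
\end{lemma}

\begin{proof}
Let $U$ be a large power of two. Define
$$ u_0:=U,\qquad u_{i+1}:=\min\big\{n,\,2^{\lfloor u_i^{1/50}\rfloor}\big\}, $$
and stop at the first index $r$ with $u_r=n$. If $U$ is large enough, then $u_{i+1}\geq 2u_i$ and $u_{i+2}\geq\min\{n,2^{u_i}\}$. In particular, $r\lesssim\logs n$.

For each $i\leq r$ divide $\{0,\ldots,n-1\}$ into consecutive \emph{blocks} of length $u_i$. A block $B$ of generation $i<r$ lies in a unique block $\widehat{B}$ of generation $i+1$. Its \emph{window} $W_B$ consists of its first $\lfloor u_i^{1/25}\rfloor$ elements. Put
$$ \kappa(a):=\sum_{i=0}^{r-1}\ \sum_{B\text{ of generation }i}\mathbf{1}_{\{a_k=0\text{ for all }k<\min\widehat{B}\}}\ \theta_{u_i}\big(a|_{W_B}\big) . $$
By (N1), (N2), and Lemma \ref{lmjump}, each generation needs $O(n)$ unknowns. Let $\mathcal{R}$ be the set of indices that belong to no window. Its complement has at most $n\sum_iu_i^{-24/25}\leq n/2$ elements.

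Fix $\rho\in\mathcal{R}$ and let $a$ be uniformly distributed subject to $v(a)=\rho$. If $\min\widehat{B}>\rho$, then the indicator in the term of $B$ vanishes. If $\min B\leq\rho$, then $\rho\notin W_B$ forces the whole window to lie before $\rho$, and the term vanishes because $\theta_{u_i}(0)=0$. We are left with the blocks $B$ that lie after $\rho$ and satisfy $\rho\in\widehat{B}$. They partition the set of indices that come after the generation $0$ block containing $\rho$. Their total length is thus between $n-\rho-U$ and $n-\rho$.

The coordinates of $a$ in the windows of these blocks are uniformly distributed. Hence each of these blocks contributes exactly its length to $\kappa(a)$, except on an event of total probability at most
$$ \sum_{i=0}^{r-1}\frac{u_{i+1}}{u_i}\,2^{-u_i^{1/50}}\leq\sum_{i=0}^{r-1}\frac{1}{u_i}\leq\frac12 . $$
This proves (\ref{eqlevel}).
\end{proof}

\begin{lemma}\label{lmternary}
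For every large $m$ there are a group $G=\FF^{D}$ with $D\lesssim m$, an ordered polynomial $F$ on $G$ with $\|F\|_2=1$, and a number $\Lambda\gtrsim m/\sqrt{\logs m}$, such that $|\{F^{*}\geq\Lambda\}|\geq 3/5$.
\end{lemma}

\begin{proof}
Choose a power of two $n$ with $m/(4\logs m)<n\leq m/(2\logs m)$. Evaluate the function $\kappa$ from Lemma \ref{lmvaluation} at the first $n$ coefficients of $x_1$. As a function on $R^2$ it has a presentation with $O(m)$ unknowns. Lemma \ref{lmlevel} with $d=2m$ turns $f$ into an ordered polynomial $\widetilde{f}$ on a group $G_1=\FF^{O(m)}$, and $\|\widetilde{f}\|_2^2=2m$ by (\ref{eqnorm}).

Let $\rho\in\mathcal{R}$. The set of $x_1$ with $v(x_1)=\rho$ has measure $\frac23\,3^{-\rho}$. By (\ref{eqshell}) and Lemma \ref{lmvaluation}, the points $x\in R^2$ satisfying $v(x_1)=\rho$, (\ref{eqlevel}), and $f^{*}(x)\geq 3^\rho m/12$ have measure at least $9^{-\rho}/6$. For each of them
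$$ \widetilde{f}^{*}(x,\cdot)\geq\lambda:=3^{m+n-U}m/12\quad\text{on a set of measure at least }9^{\rho-m-n} . $$
The level $\lambda$ does not depend on $\rho$. Summing over $\rho\in\mathcal{R}$ we get
$$ \alpha:=|\{\widetilde{f}^{*}\geq\lambda\}|\geq\frac{n}{12}\,9^{-m-n},\qquad\text{so that}\qquad\lambda^2\alpha\gtrsim m^2n . $$

We finish with the random translations of Stein \cite{Ste}. Let $k:=\lceil 1/\alpha\rceil\leq\#G_1$. The union of $k$ independent random translates of $\{\widetilde{f}^{*}\geq\lambda\}$ has expected measure at least $1-1/e>3/5$. Fix translations $-g_1,\ldots,-g_k$ attaining this, take distinct characters $\psi_1,\ldots,\psi_k$ of $G_1$, and put
$$ F(x,z):=(2mk)^{-1/2}\sum_{i=1}^{k}\widetilde{f}(x+g_i)\,\psi_i(z),\qquad(x,z)\in G:=G_1\times G_1 . $$
The summands have disjoint spectra, so $\|F\|_2=1$. A partial sum of one summand is a difference of two partial sums of $F$. Therefore $F^{*}\geq\Lambda:=\lambda(8mk)^{-1/2}$ on a set of measure at least $3/5$, and $\Lambda^2\geq\lambda^2\alpha/(16m)\gtrsim mn$.
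\end{proof}

\section{Transference to the Walsh and trigonometric systems}

In this section we prove Theorem \ref{thmfinite}. Write the polynomial from Lemma \ref{lmternary} as $F=\sum_jc_j\chi_j$. Twice we will use the following consequence of the Cauchy-Schwarz and Chebyshev inequalities. If $\sum_j|c_j|^2\leq 1$, then for any functions $g_j,\tilde{g}_j$
\begin{equation}\label{eqerror}
\Big|\Big\{\max_k\Big|\sum_{j\leq k}c_j(g_j-\tilde{g}_j)\Big|>1\Big\}\Big|\leq\sum_j\|g_j-\tilde{g}_j\|_2^2 .
\end{equation}

We pass to the Walsh system by a random coding argument of the kind used in information theory. For $x_0,\ldots,x_L\in G$ and unimodular numbers $\zeta_1,\ldots,\zeta_L$ define functions of $\epsilon\in\{0,1\}^L$ by
$$ x(\epsilon):=x_0+\sum_{i=1}^{L}\epsilon_ix_i,\qquad
g_j(\epsilon):=\chi_j\big(x(\epsilon)\big)\prod_{i=1}^{L}\zeta_i^{\epsilon_i}=\chi_j(x_0)\prod_{i=1}^{L}z_{i,j}^{\epsilon_i}, $$
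where $z_{i,j}:=\zeta_i\chi_j(x_i)$. Their Walsh coefficients satisfy $|\widehat{g}_j(\eta)|=\prod_i\frac12|1+(-1)^{\eta_i}z_{i,j}|$. Hence
$$ \mathcal{O}_{j,k}:=\sum_{\eta}|\widehat{g}_j(\eta)|\,|\widehat{g}_k(\eta)|=\prod_{i=1}^{L}\tau(z_{i,j},z_{i,k}), $$
where
$$ \tau(z,z'):={\textstyle\frac14}\big(|1+z||1+z'|+|1-z||1-z'|\big) . $$
By the Cauchy-Schwarz inequality $\tau(z,z')\leq 1$, with equality only when $\re z=\re z'$.

Choose $x_1,\ldots,x_L,\zeta_1,\ldots,\zeta_L$ independently and uniformly. For $j\neq k$ the number $z_{i,j}$ is uniform on the circle, and $z_{i,k}/z_{i,j}$ is an independent uniform cube root of unity. The expectation of $\mathcal{O}_{j,k}$ is thus $\gamma^L$ for an absolute constant $\gamma<1$. There are $e^{O(m)}$ pairs $(j,k)$, so for $L=Cm$ with a large absolute integer $C$ we can fix a choice with $\sum_{j\neq k}\mathcal{O}_{j,k}\leq 1/10$. This sum does not involve $x_0$. By averaging we choose $x_0$ so that
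$$ \max_k\Big|\sum_{j\leq k}c_jg_j(\epsilon)\Big|=F^{*}\big(x(\epsilon)\big)\geq\Lambda $$
on a set of measure at least $3/5$.

Assign each $\eta$ to an index $j(\eta)$ that maximizes $|\widehat{g}_j(\eta)|$, and let $\tilde{g}_j$ be the projection of $g_j$ onto the frequencies assigned to $j$. These functions have disjoint spectra and norms at most $1$, and
$$ \sum_j\|g_j-\tilde{g}_j\|_2^2=\sum_{\eta}\sum_{j\neq j(\eta)}|\widehat{g}_j(\eta)|^2\leq\sum_{j\neq k}\mathcal{O}_{j,k}\leq\frac1{10} . $$
By (\ref{eqerror}), the ordered Walsh polynomial $P_1:=\sum_jc_j\tilde{g}_j$ satisfies
\begin{equation}\label{eqwalsh}
\|P_1\|_2\leq 1,\qquad|\{P_1^{*}\geq\Lambda-1\}|\geq 1/2 .
\end{equation}

Next we pass to the circle. Let $r(y)$ be the sign of $\sin 2\pi y$. Substituting $r(y_i)$ for $(-1)^{\epsilon_i}$ preserves joint distributions and replaces the Walsh functions by $W_S(y):=\prod_{i\in S}r(y_i)$ on $\mathbb{T}^L$. These have disjoint spectra, since $r$ has mean zero. For $k\in\mathbb{Z}^L$ put $\langle k\rangle:=\prod_i\max\{1,|k_i|\}$, and let $\Omega:=\{k:\langle k\rangle\leq 2^{6L}\}$. Then
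$$ \#\Omega\leq 2^{12L}\sum_{k}\langle k\rangle^{-2}=2^{12L}(1+\pi^2/3)^L\leq 2^{15L} . $$
Let $\widetilde{W}_S$ be the projection of $W_S$ onto the frequencies in $\Omega$. From
$$ \sum_{l\in\mathbb{Z}}|\widehat{r}(l)|^2|l|^{1/2}=\frac{8}{\pi^2}\sum_{l>0\text{ odd}}l^{-3/2}<2 $$
we get $\|W_S-\widetilde{W}_S\|_2^2\leq 2^{-3L}\,2^L$. There are $2^L$ sets $S$. Replacing each $W_S$ by $\widetilde{W}_S$ and using (\ref{eqerror}) and (\ref{eqwalsh}), we obtain an ordered polynomial $P_2$ on $\mathbb{T}^L$ with spectrum in $\Omega$, such that
\begin{equation}\label{eqtorus}
\|P_2\|_2\leq 1,\qquad|\{P_2^{*}\geq\Lambda-2\}|\geq 1/2-2^{-L}\geq 1/4 .
\end{equation}
If $a$ is uniform in $\{1,\ldots,2^{30L}\}^L$ and $k\neq k'$, then $k\cdot a=k'\cdot a$ with probability at most $2^{-30L}$. So we can fix $a$ for which $k\mapsto k\cdot a$ is injective on $\Omega$. Note that $|k\cdot a|<2^{37L}$ there. For every $y\in\mathbb{T}^L$ the function $P_3(x):=P_2(y+xa)$ is an ordered polynomial on $\mathbb{T}$ with the same norm as $P_2$. By averaging, it satisfies (\ref{eqtorus}) in place of $P_2$ for some $y$.

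Given $N$, take the largest $m$ with $2^{37Cm}\leq N/4$. Then $m$ is comparable to $\log N$ and $\Lambda-2\gtrsim K(N)$. In the Walsh case identify $\epsilon_i$ with the binary digits of $x$ and take $\varphi_{N/2}P_1$. In the trigonometric case take $\varphi_{3N/4}P_3$. Both polynomials have spectra in $[N/2,N)$, and Theorem \ref{thmfinite} is proved.

\section{Completing the proof}

We first reduce Theorem \ref{thmmain} to the construction of suitable blocks. Suppose that $F_1,F_2,\ldots$ are ordered polynomials with spectra in pairwise disjoint finite intervals of positive integers, and that
\begin{equation}\label{eqblocks}
|\{F_\nu^{+}\geq A_\nu\}|\geq 1/100\quad\text{for all large }\nu,\qquad A_\nu\to\infty .
\end{equation}
Translate these polynomials by independent random elements of the circle or of the dyadic group, respectively. This does not change the moduli of their coefficients. By the Borel-Cantelli lemma and Fubini's theorem, the translations can be fixed so that $F_\nu^{+}(x)\geq A_\nu$ infinitely often for a.e.\@ $x$. Let $\sigma$ permute each of the intervals according to the order of $F_\nu$, with unused indices placed last, and let it fix all other integers. The real parts of the partial sums of the rearranged series $\sum_\nu F_\nu$ are then unbounded a.e. It remains to achieve (\ref{eqblocks}) together with (\ref{eqweyl}).

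Under the assumption of part (a) there are powers of two $N_1<N_2<\cdots$, as large as we like, with $w(N_\nu)\leq\nu^{-4}K(N_\nu)^2$. Let $F_\nu$ be the polynomial from Theorem \ref{thmfinite} for $N=N_\nu$, multiplied by $\nu/K(N_\nu)$ and by a suitable fourth root of unity. Then $F_\nu^{+}\geq c\nu/2$ on a set of measure at least $1/16$. The terms of $F_\nu$ occupy positions less than $N_\nu$ both before and after the rearrangement, and
$$ \sum_\nu\|F_\nu\|_2^2\,w(N_\nu)\leq\sum_\nu\nu^{-2}<\infty . $$
This proves part (a).

For part (b) the maxima of different blocks have to add up, as they do in Tandori's examples \cite{Tan}. We arrange this by inserting localized copies of the new block at the places where the old partial sums are largest.

\begin{lemma}\label{lminsert}
Let $D$ be a sufficiently large power of two, let $F$ be an ordered polynomial with spectrum in $[0,D)$ and $\|F\|_2\leq 1$, and let $a\geq 0$. There are a polynomial $Q$ with spectrum in $[D,D^5)$ and $\|Q\|_2\leq a$, and an order of the terms of $F+Q$, such that
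$$ (F+Q)^{+}\geq F^{+}+{\textstyle\frac{c}{4}}\,aK(D)\mathbf{1}_E-H, $$
where $|E|\geq 1/32$ and $\|H\|_2\lesssim a+D^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume $a>0$. Put $M:=D^2$. For $0\leq l<M$ let $x_l$ be the midpoint of $I_l:=[l/M,(l+1)/M)$ and define
$$ \delta_l(x):=\frac1M\sum_{n=0}^{M-1}\overline{\varphi_n(x_l)}\,\varphi_n(x) . $$
This is the indicator of $I_l$ in the Walsh case and a normalized Dirichlet kernel in the trigonometric case. In both cases
$$ \|\delta_l\|_2^2=1/M,\qquad\sum_l|\delta_l|^2=1,\qquad|\delta_l|\geq 1/2\ \text{ on }I_l . $$
Let $P$ be the polynomial from Theorem \ref{thmfinite} for $N=D$, and let $\zeta_l$ be independent uniform fourth roots of unity. Extending all functions periodically, set
$$ Q_l(x):=a\,\zeta_l\,\delta_l(x)\,P(Mx)\,\varphi_l(MDx),\qquad Q:=\sum_lQ_l . $$
For $n,l<M$ and $n'<D$ both systems satisfy
$$ \varphi_n(x)\,\varphi_{n'}(Mx)\,\varphi_l(MDx)=\varphi_{n+Mn'+MDl}(x) . $$
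Thus different values of $l$ and different terms of $P$ give disjoint spectra, all contained in $[D,D^5)$, and $\|Q\|_2\leq a$. We order each $Q_l$ according to the order of $P$.

Let $S_l$ be a partial sum of $F$ with $\re S_l(x_l)=F^{+}(x_l)$. Insert $Q_l$ between the terms of $S_l$ and the remaining terms of $F$. Blocks inserted at the same place are listed by increasing $l$. Every partial sum of $F$ is either constant on $I_l$ or has derivative $O(D^{3/2})$, so $\re S_l\geq F^{+}-O(D^{-1/2})$ on $I_l$. If $R_l$ is the sum of all $Q_{l'}$ placed before $Q_l$, then
\begin{equation}\label{eqinserted}
(F+Q)^{+}\geq F^{+}-O(D^{-1/2})-|R_l|+Q_l^{+}\quad\text{on }I_l .
\end{equation}

The expectation of $|R_l(x)|^2$ is at most $a^2|P(Mx)|^2$. Hence $H_0:=\sum_l\mathbf{1}_{I_l}|R_l|$ satisfies $\|H_0\|_2\leq 6a$ except with probability at most $1/36$. For a fixed $x\in I_l$ we have $Q_l^{*}(x)\geq aP^{*}(Mx)/2$, so $Q_l^{+}(x)\geq aP^{*}(Mx)/4$ for at least one of the four values of $\zeta_l$. It follows that the set
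$$ E:=\bigcup_l\big\{x\in I_l\,:\,Q_l^{+}(x)\geq c\,aK(D)/4\big\} $$
has expected measure at least $1/16$, and so $|E|\geq 1/32$ with probability at least $1/32$. Some choice of the $\zeta_l$ has both properties, and the lemma follows from (\ref{eqinserted}).
\end{proof}

Now assume the hypothesis of part (b). Put $D_k:=2^{5^k}$ and $K_k:=K(D_k)$. By monotonicity,
$$ \sum_{D_{k+1}\leq n<D_{k+2}}\frac{\log n}{n\,w(n)\logs n}\lesssim\frac{K_k^2}{w(D_{k+1})} , $$
so the sequence $K_k\,w(D_{k+1})^{-1/2}$ is not square summable. Hence there are numbers $a_k\geq 0$ with
\begin{equation}\label{eqcoefficients}
\sum_ka_k^2\,w(D_{k+1})<\infty,\qquad\sum_ka_k^2\leq 1,\qquad\sum_ka_kK_k=\infty .
\end{equation}
Divide the sufficiently large integers $k$ into consecutive finite intervals $\mathcal{I}_\nu$ such that
$$ B_\nu:=\sum_{k\in\mathcal{I}_\nu}a_kK_k\to\infty . $$
For each $\nu$ start from the zero polynomial and apply Lemma \ref{lminsert} successively with $D=D_k$ and $a=a_k$, $k\in\mathcal{I}_\nu$. The norms remain at most $1$ by (\ref{eqcoefficients}). We arrive at an ordered polynomial $F_\nu$ with spectrum in $\bigcup_{k\in\mathcal{I}_\nu}[D_k,D_{k+1})$ and with
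$$ F_\nu^{+}\geq\frac{c}{4}\sum_{k\in\mathcal{I}_\nu}a_kK_k\mathbf{1}_{E_k}-\sum_{k\in\mathcal{I}_\nu}H_k . $$
The first sum takes values in $[0,B_\nu]$ and has mean at least $B_\nu/32$, so it is at least $B_\nu/64$ on a set of measure at least $1/64$. The second sum has $\mathrm{L}^2$ norm $O\big(1+\sum_{k\in\mathcal{I}_\nu}a_k\big)$, which is $o(B_\nu)$ because $K_k\to\infty$. Chebyshev's inequality gives (\ref{eqblocks}) with $A_\nu=cB_\nu/512$. Finally, the squared moduli of the coefficients with indices in $[D_k,D_{k+1})$ sum to at most $a_k^2$, so (\ref{eqweyl}) follows from (\ref{eqcoefficients}). This proves part (b) and completes the proof of Theorem \ref{thmmain}.

\end{document}
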